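# THE ORDER OF THE ALGEBRAIC FUNDAMENTAL GROUP OF SURFACES OF GENERAL TYPE WITH $p_g=0$ AND $K^2=3$

Claude

*Autonomous unpublished manuscript*

## Introduction.

The algebraic fundamental group of a minimal surface of general type with $p_g=0$ has order at most 5 if $K^2=1$ and at most 9 if $K^2=2$, while for $K^2=4$ it can be infinite (see [BCP]). For $K^2=3$, Mendes Lopes and Pardini [MP] showed that there are no irregular étale covers, but they left open even the finiteness of the group. Several families with a group of order 16 are known. A conjecture, recorded in [BFNP] and attributed there to Reid, asserts that 16 is the maximum.

Here this conjecture is proved (corollary (4.4)). More generally, if $K^2\le 3\chi$ and there are no irregular étale covers, then $|\pi_1^{\rm alg}|\le 16$, with equality only for $p_g=0$ and $K^2=3$ (theorem (4.3)). The earlier bound of [MP] applies only for $K^2<3\chi$, where Castelnuovo's inequality restricts the canonical map of the covers.

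As proposed by Reid ([R1], [R2]), we study the quadrics through the canonical image of an étale cover. If the cover has degree at least 17, they cut out a threefold of small degree. The adjoint system of this threefold gives a linear system on the cover whose degree is too small for it to be invariant under a free action. The threefold comes from theorem (2.1), on sets $\Gamma\subset{\bf P}^r$ imposing at most $2r+11$ conditions on quadrics. This is a special case of a conjecture of Eisenbud and Harris [H], which Petrakiev [Pe] proved for up to $2r+4$ conditions.

## Notation and conventions.

Varieties are complex and projective. We write $\equiv$ for linear equivalence, and *ruled* means birationally ruled. For a subscheme $\Gamma$ of a projective space, $h_\Gamma(k)$ is the number of conditions it imposes on forms of degree $k$. The identity map counts as an étale cover. A form is *squarefree* if it is a linear combination of squarefree monomials.

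## 1. Auxiliary results.

**(1.1)** (Mendes Lopes, Pardini [MP], th. 1.2, 1.3) *Let $S$ be a minimal surface of general type. If $p_g=0$ and $K_S^2=3$, then $S$ has no irregular étale cover. If $K_S^2<3\chi({\cal O}_S)$ and $S$ has no irregular étale cover, then $|\pi_1^{\rm alg}(S)|\le 9$.*

**(1.2)** (Castelnuovo, Harris; see [ACGH], ch. III) *Let $D\subset{\bf P}^m$, $m\ge3$, be an irreducible nondegenerate curve of degree $\delta$. The monodromy group of its general hyperplane section is the full symmetric group, and $h_D(2)\ge m+1+\min(\delta,2m-1)$. If the geometric genus of $D$ exceeds $\delta$, then $\delta\ge 3m-1$.*

**(1.3)** (del Pezzo, Bertini; see [EH]) *An irreducible nondegenerate variety of dimension $k\ge2$ in ${\bf P}^m$ has degree at least $m-k+1$. If equality holds and the degree is at least 5, the variety is a rational normal scroll, possibly a cone, with a unique ruling by $(k-1)$-planes.*

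**(1.4)** (Holomorphic Lefschetz formula [AS]) *Let $u$ be an automorphism of finite order of a smooth regular surface $Y$, and put $L(u)=1+{\rm tr}(u\,|\,H^2(Y,{\cal O}_Y))$. If $u$ has no fixed points, then $L(u)=0$. If $u$ is an involution with $k$ isolated fixed points and fixed divisor $R$, then $4L(u)=k-K_Y\cdot R$.*

The next lemma is classical.

**(1.5) Lemma.** *Let $X$ be a smooth surface with a birational morphism onto a nondegenerate surface of degree $\delta<2m-2$ in ${\bf P}^m$. Let $H$ be the pull-back of a general hyperplane and $g$ its genus. Then $g\le\delta-m+1$, $K_X\cdot H<0$, and $X$ is ruled. If moreover $q(X)=0$ and $\delta\ge10$, then $h^0(K_X+H)=g$ and $g\ne1$, and $h^0(H)=\delta+2$ if $g=0$.*

*Proof.* By Clifford's theorem ${\cal O}_H(H)$ is non-special, so $m\le\delta+1-g$. Hence $K_X\cdot H=2g-2-\delta<0$ and $X$ is ruled. If $q(X)=0$, the values of $h^0$ follow by restricting to $H$.

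Suppose $g=1$. After contractions we may assume that $H$ meets every $(-1)$-curve. Let $\Delta\in|K_X+H|$, so that $H\cdot\Delta=0$. If $\Delta\ne0$, the index theorem gives a component $E$ of $\Delta$ with $E^2<0$ and $K_X\cdot E=\Delta\cdot E<0$. This is a $(-1)$-curve disjoint from $H$, a contradiction. So $H\equiv-K_X$ and $\delta\le9$. $\diamondsuit$

Let $J$ be a space of squarefree forms of degree $k$ in $z_1,\dots,z_m$. We call $J$ *symmetric* if, for every permutation $\tau$, it is preserved by a ring automorphism of ${\bf C}[z]$ which acts on ${\bf C}$ as a field automorphism and sends each $z_i$ to a multiple of $z_{\tau(i)}$.

List the squarefree monomials of degree $k$ in dictionary order. A monomial is *standard* for $J$ if it is not congruent modulo $J$ to a linear combination of earlier ones. The standard monomials give a basis of the squarefree forms modulo $J$. The following is the basic fact of algebraic shifting [Ka]. It is applied to quadrics through points in [Pe], §3.

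**(1.6) Lemma.** *Let $J$ be symmetric and let $z_{i_1}\cdots z_{i_k}$ be standard, with $i_1<\dots<i_k$. If $j_1<\dots<j_k$ and $j_h\le i_h$ for all $h$, then $z_{j_1}\cdots z_{j_k}$ is standard.*

*Proof.* Let $\mu$ be a non-standard monomial containing $z_i$ but not $z_{i+1}$, and let $\tau=(i,i+1)$. It suffices to show that $\tau\mu$ is non-standard. Let $\mu'$ precede $\mu$. If $\mu'$ contains $z_i$ but not $z_{i+1}$, then $\tau\mu'$ precedes $\tau\mu$. Otherwise $\tau\mu'$ equals or precedes $\mu'$, so again it precedes $\tau\mu$. Now apply the automorphism associated with $\tau$ to a relation expressing $\mu$ in terms of earlier monomials. $\diamondsuit$

## 2. Quadrics through a set of points.

A finite set $\Gamma$ spanning ${\bf P}^r$ is in *symmetric position* if every permutation of $\Gamma$ is induced by a field automorphism of ${\bf C}$ acting on coordinates (cf. [Pe]). Such automorphisms preserve dimensions, lengths and linear independence, and this is what "by symmetry" will mean.

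For instance, any $r+1$ points of $\Gamma$ are independent, and a quadric through $h_\Gamma(2)$ points of $\Gamma$ contains $\Gamma$. Using products of three linear forms one also gets $h_\Gamma(3)\ge\min(|\Gamma|,3r+1)$.

**(2.1) Theorem.** *Let $r\ge13$, and let $\Gamma\subset{\bf P}^r$ be a set of $3r+12$ points in symmetric position with $h_\Gamma(2)\le 2r+11$ and $h_\Gamma(3)<3r+12$. Then the scheme $Z$ defined by the quadrics containing $\Gamma$ is smooth of dimension 1 at every point of $\Gamma$.*

*Proof.* We show that $Z$ lies in a smooth curve near each point of $\Gamma$, and then use syzygies to show that no quadric can cut that curve down to a finite scheme.

*(a) The standard monomials.* Put $a=r-1\ge12$. Choose coordinates $x_0,x_1,y_1,\dots,y_a$, in this order, whose coordinate points belong to $\Gamma$. Let $p_j$ be the coordinate point where $y_j\ne0$, and put $\Lambda=\{x_0=x_1=0\}$. Then $\Gamma\cap\Lambda=\{p_1,\dots,p_a\}$.

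The space $I$ of quadrics through $\Gamma$ is a symmetric space of squarefree forms. It contains no product of two linear forms, because $|\Gamma|>2r$. By (1.6), its standard monomials are:

- the $r$ monomials $x_0x_1,x_0y_1,\dots,x_0y_a$;
- the monomials $x_1y_1,\dots,x_1y_f$, for some $f\ge 0$;
- a number $c$ of monomials $y_jy_k$, among which those divisible by $y_1$ are $y_1y_2,\dots,y_1y_{e+1}$, for some $e\ge0$.

Since $h_\Gamma(2)=2r+1+f+c$, we have $f+c\le10$. By (1.6), $c=0$ if $e=0$, and $f\ge e+1$ if $e>0$. Therefore
$$e\le c,\qquad c+e\le9,\qquad e\le4. \tag{1}$$

A bar will denote restriction to $\Lambda$. The standard monomials of $\bar I$ are the $c$ monomials above, and by (1.6) they involve only $y_1,\dots,y_{e+1}$. The space $N\subset I$ of quadrics containing $\Lambda$ has dimension
$$\nu=a-f\ge c+2. \tag{2}$$

We also need a bound in degree 3. Regard the standard monomials as the edges of a graph. Modulo the ideal generated by $I$, every cubic is a combination of cubes of variables, monomials $z^2z'$ with $zz'$ an edge, and triangles of the graph. At most 10 edges avoid $x_0$. So there are at most 10 triangles through $x_0$, and at most 10 others. Hence
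$$h_Z(3)\le (r+1)+2(r+10)+20=3r+41. \tag{3}$$

*(b) The local structure of $Z$.* Write the elements of $N$ as $Q=x_0w_1-x_1w_0$, with $w_0,w_1$ linear. If $Q'=x_0w_1'-x_1w_0'$ is another element, then $w_0w_1'-w_1w_0'$ vanishes at the $2r+13$ points of $\Gamma\setminus\Lambda$. So it belongs to $I$. (This is the classical construction of a scroll through $\Gamma$; see [H], [Pe].) Moreover
$$w_iQ'-w_i'Q=x_i(w_0w_1'-w_1w_0'),\qquad i=0,1. \tag{4}$$

A nonzero $Q\in N$ cannot be singular at all the $p_j$, since it would then be a binary form in $x_0,x_1$, hence reducible. By symmetry, for each $j$ there is a quadric $P_j\in N$ which is smooth at $p_j$.

For $k<a$ the monomial $y_ky_a$ is congruent modulo $\bar I$ to a form in $y_1,\dots,y_{e+1}$. By symmetry, for all $j\ne k$ there is $R_{jk}\in I$ such that $\bar R_{jk}-y_jy_k$ does not involve $y_j$.

For fixed $j$, the $r-1$ quadrics $P_j$ and $R_{jk}$ have independent differentials at $p_j$. They define a smooth germ of curve $B_j$, which is not tangent to $\Lambda$ and which contains the germ of $Z$ at $p_j$.

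If $Z$ contains some $B_j$, the theorem follows by symmetry. So assume from now on that there is an integer $\ell\ge1$ with
$${\cal O}_{Z,p}\simeq{\bf C}[t]/(t^\ell)\quad\hbox{for every }p\in\Gamma .$$

Near $p_j$ we set $y_j=1$ and fix a parameter $t$ on $B_j$. For $Q\in I$, let $o_j(Q)$ be the coefficient of $t^\ell$ in $Q|_{B_j}$. This is a nonzero linear form on $I$. Applying (4) with $Q=P_j$, and using $x_i(p_j)=0$, we see that $o_j$ vanishes on $N$. Thus $o_j$ is defined on $\bar I$.

Let $\bar I_j\subset\bar I$ be the space of forms not involving $y_j$, and let $\sigma_j$ be the restriction of $o_j$ to $\bar I_j$. The $\bar R_{jk}$ span a complement of $\bar I_j$ and are killed by $o_j$. Hence $\sigma_j\ne0$.

The hyperplane $J_j=\ker\sigma_j$ does not depend on the choice of $B_j$. Indeed, it consists of the elements of $\bar I_j$ having a lift to $I$ whose germ lies in ${\mathfrak m}{\cal I}_Z$, where ${\mathfrak m}$ is the maximal ideal of $p_j$. Such a lift is clearly killed by $o_j$. Conversely, if $o_j(Q)=0$, then modulo ${\mathfrak m}{\cal I}_Z$ the germ of $Q$ is a linear combination of $P_j$ and the $R_{jk}$. If also $\bar Q\in\bar I_j$, restricting differentials to $\Lambda$ shows that the $R_{jk}$ do not occur, and subtracting a multiple of $P_j$ gives the required lift. So symmetry applies to the spaces $J_j$.

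Finally, on $B_j$ write $x_i=\xi_it+\cdots$, where $(\xi_0,\xi_1)\ne(0,0)$. Every $Q=x_0w_1-x_1w_0\in N$ vanishes on $B_j$ to order at least $\ell+1\ge2$. Hence
$$w_i(p_j)=\rho_j(Q)\,\xi_i,\qquad i=0,1,$$
for a linear form $\rho_j$ on $N$. Its kernel consists of the quadrics singular at $p_j$. Thus the $\rho_j$ span $N^\vee$, and by symmetry any $\nu$ of them are independent.

*(c) A constraint on syzygies.* Let $T$ be the quotient of the space of squarefree cubics in $y_1,\dots,y_a$ by the symmetric subspace $\sum_j y_jJ_j$. There are elements $\epsilon_j\in T$ such that
$$y_jQ=\sigma_j(Q)\,\epsilon_j\ \hbox{ in }T,\qquad\hbox{for all }Q\in\bar I_j. \tag{5}$$

We claim that *any $\nu$ of the $\epsilon_j$ are linearly independent.*

Let $\Gamma_\ell$ be the union of the components of $Z$ supported on $\Gamma$. The socle of $H^0({\cal O}_{\Gamma_\ell}(3))$ is a direct sum of lines ${\bf C}t^{\ell-1}$, one for each point of $\Gamma$. Let $U$ be the subspace of the socle consisting of restrictions of cubics.

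The space $U$ is not the whole socle. For $\ell=1$ this is the hypothesis on $h_\Gamma(3)$. For $\ell\ge2$ the contrary would give
$$h_Z(3)\ge|\Gamma|+h_\Gamma(3)\ge6r+13,$$
contradicting (3). By symmetry $U$ contains none of the lines. Hence there is a linear form on the socle which vanishes on $U$ and takes a nonzero value $\lambda_j$ on the generator $t^{\ell-1}$ at each $p_j$.

Now suppose $\sum b_j\epsilon_j=0$. This means that there are $Q_j\in I$ with
$$\bar Q_j\in\bar I_j,\qquad \sigma_j(\bar Q_j)=b_j,\qquad \sum y_j\bar Q_j=0 .$$
So $F=\sum y_jQ_j$ can be written as $x_0q_1-x_1q_0$, with $q_0,q_1$ quadrics. On $B_j$ we have $F=b_jt^\ell$ modulo $t^{\ell+1}$. For $Q=x_0w_1-x_1w_0\in N$, consider the cubic $F'=w_0q_1-w_1q_0$. It satisfies
$$x_iF'=w_iF-q_iQ,\qquad i=0,1 .$$

This identity shows that $F'$ vanishes on $Z$ away from $\Lambda$. It also shows that $F'=\rho_j(Q)\,b_j\,t^{\ell-1}$ modulo $t^\ell$ on $B_j$. So the restriction of $F'$ to $\Gamma_\ell$ lies in $U$, and therefore $\sum\lambda_jb_j\rho_j=0$ on $N$. If at most $\nu$ of the $b_j$ are nonzero, they must all vanish. This proves the claim.

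*(d) Reducible quadrics in $\Lambda$.* For a set of indices $E\subset\{1,\dots,a\}$ and an index $k\notin E$, let $L_k(E)$ be the space of linear forms $l$ in the variables $y_j$, $j\in E$, such that $y_kl\in\bar I$.

The monomials $y_ky_j$, $j\ne k$, span a space of dimension $e$ modulo $\bar I$, and by symmetry any $e$ of them are independent. Hence $\dim L_k(E)=\max(0,|E|-e)$. This space is spanned by forms with $e+1$ terms, and each such form is determined up to a scalar by the variables occurring in it.

We claim that
$$\sigma_s(y_kl)=0\qquad\hbox{for } l\in L_k(E)\hbox{ and }s\notin E\cup\{k\}. \tag{6}$$

We may assume $|E|=e+1$. By (1), there is a set $E'$ of $c+1$ indices disjoint from $E\cup\{k\}$. Since $\bar I$ has codimension $c$ among squarefree quadrics, there is a nonzero $y=\sum_{j\in E'}b_jy_j$ with $yl\in\bar I$. Computing the class of $y\,y_k\,l$ in two ways by (5), we get
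$$\sum_{j\in E'}b_j\,\sigma_j(y_kl)\,\epsilon_j=\sigma_k(yl)\,\epsilon_k .$$
This relation involves $c+2\le\nu$ of the $\epsilon_j$. By (c), $\sigma_j(y_kl)=0$ for some $j\in E'$. Exchanging $j$ and $s$ by symmetry gives (6).

By (5) and (6), for distinct indices $k,k'\notin E$,
$$y_ky_{k'}\,l=0\ \hbox{ in }T,\qquad\hbox{for all } l\in L_k(E)+L_{k'}(E). \tag{7}$$

Let $i$ be the dimension of the span in $T$ of the monomials $y_ky_{k'}y_j$, $j\ne k,k'$. By symmetry, $i$ does not depend on $k,k'$, and any $i$ of these monomials are independent. By (7), $i\le e$.

The standard cubic monomials divisible by $y_1y_2$ are $y_1y_2y_3,\dots,y_1y_2y_{i+2}$. By (1.6), all standard cubic monomials involve only $y_1,\dots,y_{i+2}$. Using (c), (1) and (2), we obtain
$$\binom{i+2}{3}\ge\dim T\ge\nu\ge e+2 .$$
Since $i\le e\le4$, it follows that
$$\hbox{either}\quad i=e,\qquad\hbox{or}\quad (e,i)=(4,3). \tag{8}$$

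*(e) The contradiction.* The spaces $J_a\subset\bar I_a$ are symmetric in $y_1,\dots,y_{a-1}$, and $\bar I_a$ has the same standard monomials as $\bar I$. So $J_a$ has exactly one further standard monomial, say $\mu=y_by_{b'}$ with $b<b'$.

Let $Q\in\bar I_a$ be the unique element equal to $\mu$ minus a combination of earlier standard monomials of $\bar I$. Since $\mu$ is standard for $J_a$, we have $\sigma_a(Q)\ne0$.

If $b=1$, then $y_1$ divides $Q$, contradicting (6). So $b\ge2$. By (1.6) applied to $J_a$, the monomial $y_1y_{b'}$ is standard for $\bar I$, so $b'\le e+1$. Thus $Q$ involves only $y_1,\dots,y_{e+1}$, and each of its monomials is divisible by one of $y_1,\dots,y_b$.

If $e=4$, then $b=2$. Otherwise $y_2y_3$ and $y_2y_4$ would be standard for $\bar I$, giving $c\ge6$, contrary to (1).

Let $E$ be the set of the last $e+2$ indices. It is disjoint from $\{1,\dots,e+1\}$, because $2e+3<a$. For $k\le b$ the space $L_k(E)$ has dimension 2. By (7), the sum of any two of these spaces has dimension at most $e+2-i$. If $i=e$, they all coincide. If $(e,i)=(4,3)$, there are only two of them, and they intersect nontrivially. So by (8) there is a nonzero form
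$$y=\sum_{j\in E}b_jy_j\in L_1(E)\cap\dots\cap L_b(E).$$

By (7), the product of $y$ with each monomial of $Q$ is zero in $T$. Hence
$$0=yQ=\sum_{j\in E}b_j\,\sigma_j(Q)\,\epsilon_j .$$
As $|E|=e+2\le\nu$, part (c) gives $\sigma_j(Q)=0$ for some $j\in E$. An automorphism which exchanges $p_j$ and $p_a$ and fixes the other points of $\Gamma$ sends $Q$ to a multiple of itself, by the uniqueness of $Q$. So $\sigma_a(Q)=0$, a contradiction. $\diamondsuit$

**(2.2) Observation.** The bound $r\ge13$ cannot be lowered. A general canonical curve of genus 13 meets a generic quadric in 48 points of ${\bf P}^{12}$ in symmetric position. These points have $h_\Gamma(2)=35$ and $h_\Gamma(3)=47$, and they are cut out by quadrics.

## 3. The canonical map of an étale cover.

In this section, and in (4.1) and (4.2), $S$ is a minimal surface of general type with $K_S^2=3\chi({\cal O}_S)$. We let $\pi:Y\to S$ be a connected étale Galois cover with group $G$, and we assume that
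$$n:=|G|\ge16,\qquad q(Y)=0 .$$
Put $K=K_Y$ and $\chi=\chi({\cal O}_Y)=n\chi({\cal O}_S)$. Then $K^2=3\chi$ and $p_g(Y)=\chi-1$. We denote by $\phi$ the canonical map of $Y$ and by $\Sigma\subset{\bf P}^{\chi-2}$ its image.

**(3.1) Lemma.** *Let $G$ act on ${\bf P}^s$, $s\ge1$. Let $\psi:Y\dashrightarrow{\bf P}^s$ be an equivariant rational map with nondegenerate image, given by a subsystem of $|M|$ without fixed components.*

*(i) If the image is a curve, then $K\cdot M\ge ns$.*

*(ii) If the image is a surface and the action is induced by a linear one, then $K\cdot M\ge3n$.*

*Proof.* Let $L$ be a nef divisor on $S$ which is not numerically trivial. Then $K_S\cdot L>0$, the integers $K_S\cdot L$ and $L^2$ have the same parity, and $(K_S\cdot L)^2\ge3L^2$ by the index theorem. It follows that $K_S\cdot L\ge2$, and that $K_S\cdot L\ge3$ if $L^2>0$.

In case (ii) the bundle ${\cal O}_Y(M)$ is $G$-linearized. Since $G$ acts freely, $M\equiv\pi^*L$ with $L$ nef and $L^2>0$. So $K\cdot M=nK_S\cdot L\ge3n$.

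In case (i), since $q(Y)=0$, the Stein factorization of $\psi$ gives an equivariant map $Y\dashrightarrow{\bf P}^1$. If $F$ is its general fibre, then $M\equiv mF$ with $m\ge s$. The tangent bundle ${\cal O}_{{\bf P}^1}(2)$ is $G$-linearized, so $2F\equiv\pi^*L$ with $L$ nef. Hence $K\cdot F=\frac n2K_S\cdot L\ge n$. $\diamondsuit$

**(3.2) Proposition.** *The system $|K|$ is base point free and $\phi$ is birational.*

*Proof.* Let $|M|$ be the moving part of $|K|$. If $\Sigma$ were a curve, (3.1) would give $3\chi\ge K\cdot M\ge16(\chi-2)$, which is false. So $\Sigma$ is a surface, of degree at least $\chi-3$. The degree $d$ of $\phi$ is then at most 3.

The fixed part of $|K|$ is $G$-invariant, so $M$ is a pull-back from $S$. The base points of $|M|$, including infinitely near ones, are permuted freely by $G$. Hence $K^2-d\deg\Sigma$ is a non-negative multiple of $n$. If it is zero, then $|M|$ is free and $M^2=K^2$, so $|K|$ is free by the index theorem. Thus
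$$|K|\hbox{ is free as soon as } d\deg\Sigma>3\chi-16. \tag{9}$$

*(a) Suppose $d=2$.* Then $\deg\Sigma\le3\chi/2<2\chi-6$, so $\Sigma$ is ruled by (1.5). The involution $\iota$ determined by $\phi$ therefore acts as $-1$ on $H^0(K)$. It commutes with $G$.

Let $u\in G$, $u\ne1$. By (1.4), $u$ has trace $-1$ on $H^2({\cal O}_Y)$, so $L(u\iota)=2$. In particular $u\iota$ is not the identity, and it has a fixed point. Then $u^2=(u\iota)^2$ has a fixed point, so $u^2=1$. Hence $G$ is abelian (cf. [Be], cor. 5.8).

The group $G$ now acts freely on the fixed locus of the involution $u\iota$. With the notation of (1.4), $n$ divides both $k$ and $K\cdot R$. So $n$ divides $4L(u\iota)=8$, a contradiction.

*(b) Suppose $d=3$.* By (9), $|K|$ is free and $\deg\Sigma=\chi$. Let $X$ be an equivariant resolution of $\Sigma$. It is regular, and in the notation of (1.5) we have $g\in\{0,2,3\}$.

If $g=0$, then $|H|$ maps $X$ onto a scroll as in (1.3), and the ruling gives an equivariant map $X\dashrightarrow{\bf P}^1$ of degree 1 on $H$. If $g=2$ or $3$, consider instead the map given by $|K_X+H|$, which has degree at most 4 on $H$.

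A general canonical curve of $Y$ is a triple cover of $H$. So composing with $Y\dashrightarrow X$ gives a map as in (3.1) whose moving divisor has degree at most $12<n$ with respect to $K$. This is a contradiction.

*(c) Hence $d=1$.* Resolve the base points of $|M|$. The canonical class of the resulting surface is the sum of the moving divisor and an effective divisor. By adjunction, the general hyperplane section of $\Sigma$ has geometric genus at least $\deg\Sigma+1$. By (1.2), $\deg\Sigma\ge3\chi-10$, and so $|K|$ is free by (9). $\diamondsuit$

## 4. The order of the fundamental group.

**(4.1) Proposition.** *If $\chi\ge17$, then $\Sigma$ lies on an irreducible $G$-invariant threefold $W\subset{\bf P}^{\chi-2}$ of degree at most $\chi+6$, which is smooth at the general point of $\Sigma$.*

*Proof.* Let ${\cal Z}$ be the scheme defined by the quadrics through $\Sigma$. Choose a countable algebraically closed field $k_0\subset{\bf C}$ over which $Y$ and $\phi$ are defined. Take two hyperplanes whose coefficients are algebraically independent over $k_0$. They intersect in a space ${\bf P}^r$, with $r=\chi-4\ge13$.

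By (3.2), $\Gamma=\Sigma\cap{\bf P}^r$ consists of $3\chi=3r+12$ points, and we identify it with its preimage in $Y$. By (1.2), its Galois group over the field generated by $k_0$ and the coefficients is the full symmetric group. The elements of this group extend to automorphisms of ${\bf C}$, so $\Gamma$ is in symmetric position.

On $Y$ we have the Koszul sequence
$$0\to{\cal O}_Y((j-2)K)\to{\cal O}_Y((j-1)K)^{\oplus2}\to{\cal I}_\Gamma(jK)\to0 .$$
For $j=2,3$ it is exact on global sections, because $q(Y)=0$. Since $h^0(2K)=4\chi$ and $h^0(3K)=10\chi$, we obtain
$$h_\Gamma(2)\le4\chi-(2\chi-3)=2r+11,\qquad h_\Gamma(3)\le10\chi-(7\chi+1)=3r+11 .$$
The case $j=2$ also shows that every quadric of ${\bf P}^r$ through $\Gamma$ is the restriction of a quadric through $\Sigma$.

By theorem (2.1), ${\cal Z}\cap{\bf P}^r$ is smooth of dimension 1 at each $p\in\Gamma$. The components of ${\cal Z}$ are defined over $k_0$, so ${\bf P}^r$ meets them properly. Thus ${\cal Z}$ has dimension 3 at $p$. Its tangent space at $p$ has dimension at most 3, so ${\cal Z}$ is smooth there.

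The point $p$ lies on no proper closed subset of $\Sigma$ defined over $k_0$. Hence the component $W$ of ${\cal Z}$ through $p$ contains $\Sigma$, and it is the only component that does. In particular it is $G$-invariant.

The irreducible curve $D=W\cap{\bf P}^r$ lies on the same quadrics as $\Gamma$. By (1.2),
$$r+1+\min(\deg W,2r-1)\le2r+11 .$$
As $r\ge13$, this gives $\deg W\le r+10=\chi+6$. $\diamondsuit$

**(4.2) Proposition.** *One has $\chi=n=16$.*

*Proof.* Suppose $\chi\ge17$. Let $W$ be as in (4.1) and put $\delta=\deg W$. Let $\tilde W\to W$ be an equivariant resolution which is an isomorphism over the smooth locus. Then $\phi$ lifts to an equivariant rational map $Y\dashrightarrow\tilde W$.

Let $H$ denote the hyperplane class on $\tilde W$ and its restrictions. A general hyperplane pulls back to a smooth surface $X\subset\tilde W$ and to a smooth curve $C\in|K|$ of genus $3\chi+1$. The curve $C$ maps birationally onto a curve $\bar C\subset X$ with $H\cdot\bar C=3\chi$.

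Lemma (1.5) applies to $X$ with $m=\chi-3$. So $X$ is ruled, and its sectional genus $g$ satisfies
$$\chi-4+g\le\delta\le\chi+6,\qquad g\le10. \tag{10}$$

By Kawamata–Viehweg vanishing, $H^1({\cal O}_{\tilde W})\simeq H^1({\cal O}_X)$. So every holomorphic 1-form on $X$ extends to $\tilde W$, and it pulls back to zero on $C$ because $q(Y)=0$. If $X$ were irregular, $\bar C$ would then lie in a fibre of its ruling and would be rational. Hence $q(X)=q(\tilde W)=0$, and $g\ne1$ by (1.5).

*(a) Suppose $g=0$.* Then $h^0(\tilde W,H)=\delta+3$, so $|H|$ maps $\tilde W$ onto a scroll $W'$ as in (1.3). The projection $W'\to W$ is finite and birational, hence an isomorphism over the smooth locus of $W$. The ruling of $W'$ thus induces an equivariant map $Y\dashrightarrow{\bf P}^1$, whose general fibre $M$ is sent by $\phi$ into a plane. This map is non-constant because $\Sigma$ is nondegenerate.

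Put $j=\lfloor(\chi-2)/3\rfloor$. Any $j$ planes of ${\bf P}^{\chi-2}$ lie in a hyperplane, so $K-jM$ is effective. Therefore
$$K\cdot M\le\frac{3\chi}{j}\le\frac{9\chi}{\chi-4}<12,$$
contradicting (3.1).

*(b) Suppose $2\le g\le10$.* We have $H^1(K_{\tilde W}+H)=0$ by vanishing, and $H^0(K_{\tilde W}+H)=0$ because $K_X\cdot H<0$. So restriction gives an isomorphism
$$H^0(\tilde W,K_{\tilde W}+2H)\simeq H^0(X,K_X+H),$$
and these spaces have dimension $g$. The group $G$ acts linearly on the first one. No nonzero section vanishes on $\bar C$, since $(K_X+H)\cdot H=2g-2<H\cdot\bar C$.

Consequently $|K_{\tilde W}+2H|$ induces a map $\psi:Y\dashrightarrow{\bf P}^{g-1}$ as in (3.1). Let $M$ be its moving divisor, and let $|B|$ be the moving part of $|K_X+H|$ on $X$. Then $B$ is nef and $B\cdot H\le2g-2$. Since $C$ avoids the base points of $\psi$, we have $K\cdot M\le B\cdot\bar C$. Setting $R_j=jH-\bar C$, we get
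$$K\cdot M\le 2j(g-1)-B\cdot R_j. \tag{11}$$

For $j\ge3$, Riemann–Roch on $X$ and on $C$ gives
$$h^0(R_j)\ge h^0(X,jH)-h^0(C,jK)\ge1+\binom{j+1}{2}\delta-j(g-1)-3\chi(j-1).$$
By (10), therefore,
$$h^0(R_5)\ge3\chi+10g-54,\qquad h^0(R_4)\ge\chi+6g-35,\qquad h^0(R_3)\ge3g-20 .$$

Thus $R_5$ is effective, and (11) gives $K\cdot M\le10(g-1)<n(g-1)$. By (3.1), the image of $\psi$ is a surface and
$$K\cdot M\ge3n\ge48 .$$
This forces $g\ge6$. Then $R_4$ is effective, and (11) gives $g\ge7$. Then $R_3$ is effective, and (11) gives $g\ge9$.

The map of $\tilde W$ given by $|K_{\tilde W}+2H|$ has image of dimension at least 2. Hence its restriction to the general surface $X$ is generically finite. So a general $B$ is reduced and irreducible, and $B^2\ge g-2$.

If $B\cdot R_3<B^2$, then $R_3-B$ is not effective, and restricting to $B$ gives $h^0(R_3)\le B\cdot R_3+1$. So in any case
$$B\cdot R_3\ge\min(g-2,\,3g-21)\ge g-3 .$$
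By (11), $K\cdot M\le5g-3\le47$, a contradiction.

Hence $\chi\le16$. Since $n\ge16$ divides $\chi$, both are equal to 16. $\diamondsuit$

**(4.3) Theorem.** *Let $S$ be a minimal surface of general type with $K_S^2\le3\chi({\cal O}_S)$ and with no irregular étale cover. Then $\pi_1^{\rm alg}(S)$ is finite of order at most 16. If its order is 16, then $p_g(S)=0$ and $K_S^2=3$.*

*Proof.* By (1.1) we may assume $K_S^2=3\chi({\cal O}_S)$. By (4.2), every connected étale Galois cover of $S$ has degree at most 16, and degree 16 occurs only if $\chi({\cal O}_S)=1$. Since $q(S)=0$, the statement follows. $\diamondsuit$

**(4.4) Corollary.** *If $S$ is a minimal surface of general type with $p_g=0$ and $K_S^2=3$, then $|\pi_1^{\rm alg}(S)|\le16$. In particular, the torsion subgroup of ${\rm Pic}(S)$ has order at most 16.*

*Proof.* By (1.1), $S$ has no irregular étale cover, so (4.3) applies. The torsion subgroup of ${\rm Pic}(S)$ is dual to the abelianization of $\pi_1^{\rm alg}(S)$. $\diamondsuit$

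**(4.5) Observations.**

1. The bound is sharp. The Burniat surfaces with $K^2=3$ have fundamental group $Q_8\times{\bf Z}_2$, and three other groups of order 16 are known to occur (see [BC], [BFNP]). By (3.2), for any surface attaining the bound, the canonical map of the cover of degree 16 is a birational morphism onto a surface of degree 48 in ${\bf P}^{14}$.

2. The theorem concerns only the finite quotients of the topological fundamental group. It does not decide whether that group is itself finite.
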